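# Morse scalar curvatures with many critical points: existence without pinching

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an existence theorem for the conformally prescribed scalar curvature problem in dimension $n\ge5$ that requires no pinching, symmetry or index count. It holds in every conformal class of positive Yamabe invariant. Within any uniformly compact family of positive functions, a Morse function with non-zero Laplacian at its critical points is attained as soon as enough of these points have negative Laplacian. The proof uses a commutative product on the sublevels of the energy, for which the absence of tower bubbles becomes the vanishing of squares.

*Key Words:* Conformal geometry, critical points at infinity, persistent homology, Sullivan models.

**Contents.** 1. Introduction. 2. Variational setting and preliminaries. 3. Persistent homology classes. 4. Products at infinity. 5. A free model for the sublevels. 6. Counting critical points. 7. Appendix.

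## 1 Introduction

The question of which functions are scalar curvatures in a given conformal class was raised by Nirenberg for the round sphere and studied in general by Kazdan and Warner [16]. On a closed connected manifold $(M,g_0)$ of dimension $n\ge3$, the metric $u^{\frac4{n-2}}g_0$ has scalar curvature $K$ exactly when

$$L_{g_0}u:=-c_n\Delta u+R_{g_0}u=Ku^{\frac{n+2}{n-2}},\qquad u>0,\qquad c_n=\tfrac{4(n-1)}{n-2}.\tag{1.1}$$

We take the Yamabe invariant and $K$ to be positive. Solutions need not exist: on the sphere no non-constant affine function is attained.

Many sufficient conditions concern Morse functions with

$$\Delta K(x)\ne0\quad\text{whenever }\nabla K(x)=0,\tag{1.2}$$

and involve the set $\mathcal C_-(K)=\{\nabla K=0,\ \Delta K<0\}$. Bahri and Coron [6] solved (1.1) on $S^3$ when the Morse indices $m(K,x)$ satisfy

$$\sum_{x\in\mathcal C_-(K)}(-1)^{m(K,x)}\ne(-1)^n,\tag{1.3}$$

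see also [25]. Dimension four, and functions with flat critical points, were treated in [8], [17], [18]. On three-manifolds other than the round sphere every positive function is attained [13].

For $n\ge5$ any number of points of $\mathcal C_-(K)$ can carry bubbles at once, and the count behind (1.3) breaks down. Existence is known for $K$ close to a constant [10], [2], [11], [1], under conditions on the values of $K$ along suitable paths [9], and in terms of an invariant of the flow introduced by Bahri [4]. For non-Morse functions with rotational symmetry see [27].

Malchiodi and Mayer [20], [21] approached this range through the equation

$$L_{g_0}u=Ku^{\frac{n+2}{n-2}-\tau},\qquad 0<\tau\ll1.\tag{1.4}$$

They showed that its solutions with bounded energy and zero weak limit never form towers or clusters, and correspond one to one to the non-empty subsets of $\mathcal C_-(K)$. In [22] they deduced existence on Einstein manifolds in two cases:

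- $K_{\max}/K_{\min}\le2^{\frac1{n-2}}$ and (1.3) holds;
- $K_{\max}/K_{\min}\le(3/2)^{\frac1{n-2}}$ and $\sharp\,\mathcal C_-(K)\ge2$.

The possibility of relaxing or removing the pinching is raised in [22, Remark 1.1].

We show that the pinching and the Einstein condition can both be dropped once $\mathcal C_-(K)$ is large. Let $Y_n$ be the Yamabe invariant of the round sphere.

**Theorem 1.** *For $n\ge5$ and any $\Lambda\ge1$ there is $\epsilon=\epsilon(n,\Lambda)>0$ with the following property. For every closed manifold $(M^n,g_0)$ of positive Yamabe invariant and every $r>0$ there is $N_0=N_0(M,g_0,\Lambda,r)$ such that (1.1) is solvable for every smooth positive Morse function $K$ satisfying (1.2),*

$$K_{\max}\le\Lambda K_{\min},\qquad K(x)\le(1+\epsilon)K(y)\ \text{ whenever }d(x,y)\le r,\tag{1.5}$$

*and $\sharp\,\mathcal C_-(K)\ge N_0$. The resulting metric has total scalar curvature at most $4Y_n^{n/2}(\Lambda/K_{\max})^{\frac{n-2}2}$.*

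Every compact set of positive functions in $C^0(M)$ satisfies (1.5) for some $\Lambda$ and $r$. So the unsolvable Morse functions in such a set that satisfy (1.2) have boundedly many critical points of negative Laplacian. In terms of sequences this reads as follows.

**Corollary 1.1.** *Let $(M^n,g_0)$ be as above, and let $K_j$ be smooth Morse functions satisfying (1.2) and converging uniformly to a positive function. If $\sharp\,\mathcal C_-(K_j)\to\infty$, for instance if the number of local maxima diverges, then $K_j$ is the scalar curvature of a conformal metric for all large $j$.*

**Remark 1.1.** Some comments and comparisons are in order.

(a) Nothing is assumed about the indices, positions or gradient lines of the critical points, and the constant $N_0$ involves no derivative of $K$. In [22], and in Mayer's comparison of different functions [23], conditions on the values of $K$ separate the energies of different bubble configurations. Here these energies may interlace arbitrarily.

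(b) The limit in Corollary 1.1 may itself be obstructed. The density theorems on the sphere, cf. [17], produce specially designed solvable perturbations of a given function. Corollary 1.1 says that every small perturbation satisfying the generic hypotheses works, provided it has enough maxima.

(c) Critical points of positive Laplacian cannot be counted. By [22, Theorem 2] there are unsolvable functions on $S^n$ with arbitrarily many of them and with $K_{\max}/K_{\min}$ arbitrarily close to $1$.

(d) We do not compute $N_0$. In particular Theorem 1 does not recover the value $2$ obtained in [22] under pinching. We also make no claim about multiplicity.

We now explain the idea. Suppose (1.1) has no solution. Each $x_i\in\mathcal C_-(K)$ then contributes a generator $y_i$ to the homology of the sublevels, at the energy $E_i$ of a bubble centered at $x_i$. The energy is subadditive for the operation $\sqrt{u^2+v^2}$, which turns the chains on the sublevels into a commutative algebra. We prove that the generator attached to a set of points is the product of the corresponding $y_i$, and that $y_i^2$ vanishes to leading order.

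Consider two points created by a small ripple of $K$, so that $dy_2=y_1$ and $E_2-E_1$ is tiny. In a free algebra the ripple would leave no trace, since $y_1y_2$ would cancel against $y_1^2$ or $y_2^2$, according to parity. With the squares missing, $y_1y_2$ is left over at an energy close to $2E_1$. On the other hand, the number of classes that survive a fixed increase of energy is bounded under (1.5). A leftover may still be cancelled by another critical point at twice the energy. That point then produces a leftover at four times the energy, and the bound on $K_{\max}/K_{\min}$ stops the process.

The ingredients have several sources. Building cycles by superposing bubbles is due to Bahri and Coron [5], and the convexity inequality behind our product is classical [19, Theorem 7.8]. Free models come from Sullivan [26], the normal form of filtered complexes from Barannikov [7], and their use in $C^0$ problems from persistence theory [24]. The final count resembles the arithmetic of even and odd generators in [14], [15].

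The paper is organized as follows. Section 2 fixes the setting and introduces the product. Section 3 bounds the number of persistent classes. Section 4 computes the product at infinity, and Section 5 encodes it in a free model. Section 6 contains the counting argument. Two technical proofs and a list of constants are in the appendix.

## 2 Variational setting and preliminaries

Homology has rational coefficients. Let $2^*=\frac{2n}{n-2}$, and equip $W^{1,2}(M)$ with the norm $\|u\|^2=\int uL_{g_0}u$. On the cone $H_+$ of non-negative functions put

$$I(u)=\frac12\|u\|^2-\frac1{2^*}\int Ku^{2^*},\qquad I^c=\{u\in H_+:I(u)<c\}.$$

For small $\tau\ge0$ let $q=2^*-\tau$, $\bar k=\int K$ and $|w|_q^q=\bar k^{-1}\int Kw^q$. We define

$$\mathcal J_\tau(u)=\frac1n\,\bar k^{-\frac{n-2}2}\Big(\frac{\|u\|}{|u_+|_q}\Big)^n\quad\text{on }X=\{\|u\|=1,\ u_+\not\equiv0\},\qquad X_\tau^c=\{\mathcal J_\tau<c\},$$

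and extend $\mathcal J_\tau$ by scale invariance. For $u\in H_+\setminus\{0\}$ one has $\mathcal J_0(u)=\max_{t>0}I(tu)$.

For $\tau>0$ the functional $\mathcal J_\tau$ is of class $C^2$ and satisfies the Palais–Smale condition. Its critical points are multiples of positive solutions of (1.4). By Hölder's inequality $\mathcal J_\tau$ decreases to $\mathcal J_0$ as $\tau\downarrow0$. Since singular chains have compact support,

$$X^c:=X_0^c=\bigcup_{\tau>0}X^c_\tau,\qquad H_*(X^{c'},X^c)=\varinjlim_{\tau\downarrow 0}H_*(X_\tau^{c'},X_\tau^c).\tag{2.1}$$

The energy of a bubble at $a\in M$ is

$$E(a)=\tfrac1nY_n^{n/2}K(a)^{-\frac{n-2}2}.$$

Multiplying $K$ by a constant affects neither solvability nor (1.5). So we assume

$$\min E=1,\qquad E\le\kappa:=\Lambda^{\frac{n-2}2},\qquad\text{and set }\ T=2\kappa+2.\tag{2.2}$$

For $K$ Morse and satisfying (1.2), write $\mathcal C_-(K)=\{x_1,\dots,x_N\}$ and $E_i=E(x_i)$. For $S\subseteq\{1,\dots,N\}$ put $E_S=\sum_{i\in S}E_i$. The following is the main result of [20], [21], as summarized in [22, Theorem 3].

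**Proposition 2.1** (Malchiodi–Mayer). *Let $n\ge5$ and let $K$ be a positive Morse function satisfying (1.2). For each $S\neq\emptyset$ and small $\tau>0$ there is a non-degenerate critical point $u_{\tau,S}\in X$ of $\mathcal J_\tau$, with $\mathcal J_\tau(u_{\tau,S})\to E_S$ as $\tau\to0$. If $\tau_j\downarrow0$ and $u_j$ are critical points of $\mathcal J_{\tau_j}$ with bounded energy and zero weak limit, then for large $j$ each $u_j$ is one of the $u_{\tau_j,S}$.*

We also use the bubbles $\varphi_{a,\lambda}>0$ of [20, Section 2]. They are bounded by $C\big(\lambda/(1+\lambda^2d(a,\cdot)^2)\big)^{\frac{n-2}2}$ and satisfy $L_{g_0}\varphi_{a,\lambda}=O(\varphi_{a,\lambda}^{2^*-1})$. Put $\bar\alpha(a)=(4n(n-1)/K(a))^{\frac{n-2}4}$. The next facts are contained in [20, Lemma 2.1, Section 4 and the proof of Proposition 5.1] and go back to [3], [5].

**Lemma 2.1.** *Let $n\ge5$.*

*(i) There are $\bar c_0,\bar c_2>0$, with $4n(n-1)\bar c_0^{2/n}=Y_n$, such that uniformly in $a$ as $\lambda\to\infty$*

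$$\|\varphi_{a,\lambda}\|^2=4n(n-1)\bar c_0+o(\lambda^{-2}),\qquad\int K\varphi_{a,\lambda}^{2^*}=\bar c_0K(a)+\bar c_2\frac{\Delta K(a)}{\lambda^2}+o(\lambda^{-2}),$$

$$\big\|L_{g_0}\varphi_{a,\lambda}-4n(n-1)\varphi_{a,\lambda}^{2^*-1}\big\|_{L^{2n/(n+2)}}=o(\lambda^{-1}).$$

*(ii) For $S\ne\emptyset$ and $\delta_0$ small, let $\mathcal U_S$ be the set of $u$ at distance less than $\delta_0$ from some sum $\sum_{i\in S}\tilde\alpha_i\varphi_{\tilde a_i,\tilde\lambda_i}$ with $|\tilde\alpha_i-\bar\alpha(x_i)|,\ d(\tilde a_i,x_i),\ \tilde\lambda_i^{-1}<\delta_0$. Best approximation by sums of bubbles gives a decomposition*

$$u=\sum_{i\in S}\alpha_i\varphi_i+v,\qquad\varphi_i=\varphi_{a_i,\lambda_i},$$

*depending continuously on $u\in\mathcal U_S$. When the above distance tends to zero, so do $\|v\|$, $\alpha_i-\tilde\alpha_i$, $d(a_i,\tilde a_i)$ and $\lambda_i/\tilde\lambda_i-1$. Moreover, for some $c>0$,*

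$$\|v\|^2-4n(n-1)(2^*-1)\sum_{i\in S}\int\varphi_i^{2^*-2}v^2\ge c\|v\|^2.$$

We now introduce the product. For $u,v\in H_+$ let

$$u\oplus v=\sqrt{u^2+v^2}.$$

This operation is continuous, associative and commutative, with unit $0$. We have $|\nabla(u\oplus v)|^2\le|\nabla u|^2+|\nabla v|^2$ and $(u\oplus v)^{2^*}\ge u^{2^*}+v^{2^*}$. Hence

$$I(u\oplus v)\le I(u)+I(v).\tag{2.3}$$

With the shuffle product, the normalized singular chains $C_*(H_+)$ form a graded commutative differential algebra [12]. The product of two chains is supported in the $\oplus$-sum of their supports.

The set $Z=\{u\in H_+:\int Ku^{2^*}>2nT\}$ satisfies $Z\oplus H_+\subseteq Z$. Therefore

$$A=C_*(H_+)/C_*(Z)$$

is again a graded commutative differential algebra. Let $A^c=C_*(I^c)/C_*(I^c\cap Z)\subseteq A$. By (2.3),

$$A^c\cdot A^{c'}\subseteq A^{c+c'}.\tag{2.4}$$

**Lemma 2.2.** *For $c\le0$ we have $H_*(A^c)=0$. For $0<c\le T$ there are isomorphisms $H_k(A^c)\cong\tilde H_{k-1}(X^c)$ compatible with inclusions, where $\tilde H_{-1}(\emptyset)=\mathbb Q$. If $c\in(0,T]$ and $X^c=\emptyset$, the unit generates $H_*(A^c)$.*

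*Proof.* Call $O\subseteq H_+\setminus\{0\}$ *absorbing* if $tO\subseteq O$ for all $t\ge1$, and $O$ contains all large multiples of any compact subset of $H_+\setminus\{0\}$. Since $H_+\setminus\{0\}$ is convex, an absorbing set has the homology of a point.

The identity
$$t\frac d{dt}I(tu)=2I(tu)-\frac2n\int K(tu)^{2^*}$$
shows that $I^c\cap Z$ is absorbing for $c\le T$, and that $I^c$ is absorbing for $c\le0$. Hence $H_*(A^c)\cong\tilde H_*(I^c)$, and this vanishes for $c\le0$.

For $c>0$ the set $I^c$ is the union of the open sets

$$O_1=\Big\{\max_{0\le t\le1}I(tu)<c\Big\},\qquad O_2=\Big\{u\ne0:\ \max_{t\ge1}I(tu)<c\Big\}.$$

The first is star-shaped and the second is absorbing. Their intersection is $\{u\in H_+\setminus\{0\}:\mathcal J_0(u)<c\}$. It is homotopy equivalent to $X^c$, because shrinking the negative part of $u$ decreases $\mathcal J_0$. The isomorphisms follow from the Mayer–Vietoris sequence. The last claim holds because $0\in O_1$ and $I^c\cap Z\subseteq O_2$. ∎

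## 3 Persistent homology classes

In this section $K$ need not be Morse. We show that only boundedly many homology classes survive a fixed increase of energy. The next estimate is proved in the appendix.

**Lemma 3.1.** *Let $K$ be smooth and positive, and let $C_0>0$. There is $C$ such that, for all small $\tau>0$, every positive solution of (1.4) with $\|u\|\le C_0$ satisfies $\max u\le C\tau^{-C}$.*

**Proposition 3.1.** *For $K$ smooth and positive and for $\eta>0$, the rank of $H_*(X^c)\to H_*(X^{c+\eta})$ is bounded as $c$ ranges over any bounded interval.*

*Proof.* Each of these maps factors through one of finitely many maps $H_*(X^{c_1})\to H_*(X^{c_1+\eta/2})$ with $c_1\in\frac\eta2\mathbb Z$. So it suffices to prove finiteness for fixed $c$ and $\eta<1$.

*Step 1: the speed of critical values.* Differentiating in $q$ gives

$$\partial_\tau\log\mathcal J_\tau(u)=\frac nq\cdot\frac{\int Ku_+^q\log(u_+/|u_+|_q)}{\int Ku_+^q}\le\frac nq\log\frac{\sup u}{|u_+|_q}.$$

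Solutions of (1.4) have $|u|_q$ bounded below, by Sobolev's inequality. By Lemma 3.1 there is therefore $C$ such that, for small $t>0$,

$$\partial_t\mathcal J_t(u)<\omega(t):=C\log(1/t)\quad\text{if }\nabla\mathcal J_t(u)=0\text{ and }\mathcal J_t(u)\le c+1.\tag{3.1}$$

Fix $\tau_1$ so small that (3.1) holds on $(0,\tau_1]$ and $\int_0^{\tau_1}\omega<\eta/2$.

*Step 2: deformation to a fixed exponent.* Let $0<\tau<\tau_1$. We claim that for $\Gamma$ large, depending on $\tau$,

$$\partial_t\mathcal J_t-\Gamma\|\nabla\mathcal J_t\|^2\le\omega(t)\quad\text{on }\{(t,u):\tau\le t\le\tau_1,\ \mathcal J_t(u)\le c+1\}.$$

On this set $\partial_t\mathcal J_t$ is bounded. If the claim failed, there would be $(t_j,u_j)$ with $\nabla\mathcal J_{t_j}(u_j)\to0$ and $\partial_t\mathcal J_{t_j}(u_j)\ge\omega(t_j)$. The exponents stay subcritical, so a subsequence would converge to a critical point violating (3.1).

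Along the flow $\dot u=-\Gamma\nabla\mathcal J_t(u)$, $t\in[\tau,\tau_1]$, we thus have $\frac d{dt}\mathcal J_t(u(t))\le\omega(t)$. Since $\mathcal J_0\le\mathcal J_t$, the flow deforms $X_\tau^c$ into $X_{\tau_1}^{c+\eta/2}$ inside $X^{c+\eta}$. By (2.1), the image of $H_*(X^c)$ in $H_*(X^{c+\eta})$ is contained in the image of $H_*(X^{c+\eta/2}_{\tau_1})$.

*Step 3: compactness.* It remains to show that $X_{\tau_1}^{c+\eta/2}\subseteq X_{\tau_1}^{c+\eta}$ has finite rank in homology. Let $q=2^*-\tau_1$ and $F(u)=\int Ku_+^q$. For $u\in X$ put $w=L_{g_0}^{-1}(Ku_+^{q-1})$ and $Pu=w/\|w\|$.

The functions $u_t=(1-t)u+tPu$, $0\le t\le 1$, have norm at most $1$. By convexity,

$$F(u_t)\ge F(u)+qt\big(\|w\|-\langle w,u\rangle\big)\ge F(u).$$

So $\mathcal J_{\tau_1}(u_t)\le\mathcal J_{\tau_1}(u)$, and the inclusion is homotopic to $P$.

On sublevels $\|w\|\ge F(u)$ is bounded below, and $u\mapsto w$ is compact because $q<2^*$. Hence the image of $P$ lies in a compact subset of $X_{\tau_1}^{c+\eta}$. Cover it by finitely many open balls contained in the cone over $X_{\tau_1}^{c+\eta}$. Their union has finite-dimensional homology, which proves the claim. ∎

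**Corollary 3.1.** *Given $n$, $\Lambda$ and $\eta>0$ there is $\epsilon>0$ with the following property. For all $(M,g_0)$ and $r>0$ there is $b$ such that, for every $K$ satisfying (1.5) and (2.2),*

$$\operatorname{rank}\big(H_*(A^c)\to H_*(A^{c'})\big)\le b\qquad\text{whenever }c+\eta\le c'\le T.$$

*Proof.* Fix a finite partition of unity $\chi_l$ subordinate to balls $B_r(p_l)$. Define

$$\log K'=\log(1+\epsilon)\sum_l\Big\lfloor\frac{\log K(p_l)}{\log(1+\epsilon)}\Big\rfloor\chi_l.$$

As $K$ varies, only finitely many functions $K'$ occur, and $|\log K-\log K'|\le2\log(1+\epsilon)$. The functionals $\mathcal J_0$ of $K$ and $K'$ thus differ by a factor of at most $\theta=(1+\epsilon)^{n-2}$.

Choose $\epsilon$ so that $(\theta^2-1)T+\theta\eta/4\le\eta$. With the subscript indicating the function, for $0<c\le T$

$$X_K^c\subseteq X_{K'}^{\theta c}\subseteq X_{K'}^{\theta c+\eta/4}\subseteq X_K^{c+\eta}.$$

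Apply Proposition 3.1 to each of the functions $K'$ and use Lemma 2.2. ∎

## 4 Products at infinity

In this section and the next, $K$ is a positive Morse function satisfying (1.2) and (2.2), and we assume that

$$\text{(1.1) has no solution with }I(u)\le T.\tag{4.1}$$

Let $\mathcal E$ be the set of all finite sums of the $E_i$, with repetitions allowed and $0$ included. It is a discrete subset of $\mathbb R$.

**Lemma 4.1.** *If $c<c'<T$ do not belong to $\mathcal E$, then*

$$\dim H_*(A^{c'}/A^c)\le\sharp\{S\subseteq\{1,\dots,N\}:c<E_S<c'\}.$$

*In particular $A^c\subseteq A^{c'}$ is an isomorphism in homology if $[c,c']\cap\mathcal E=\emptyset$. For $0<c<1$ the unit is a basis of $H_*(A^c)$.*

*Proof.* Take critical points of $\mathcal J_{\tau_j}$ below level $T$, with $\tau_j\downarrow0$, and rescale them to solve (1.4). A weak limit $u$ is either zero or a solution of (1.1) with $I(u)=\frac1n\|u\|^2\le T$. By (4.1) it is zero.

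By Proposition 2.1, for small $\tau$ the critical points with values in $[c,c']$ are therefore the $u_{\tau,S}$ with $S\ne\emptyset$ and $c<E_S<c'$, and they are non-degenerate. By the Morse inequalities their number bounds $\dim H_*(X_\tau^{c'},X_\tau^c)$. By (2.1) it also bounds $\dim H_*(X^{c'},X^c)$. In particular $X^c=\emptyset$ for $c<1$.

Now apply Lemma 2.2. When $c<0<c'$, the additional class in reduced homology is accounted for by $S=\emptyset$. ∎

We next show that products of single bubbles attain this bound. Choose Morse coordinates $a=(a',a'')\in\mathbb R^{n-m_i}\times\mathbb R^{m_i}$ at $x_i$, in which

$$E(a)=E_i+|a'|^2-|a''|^2.$$

With the notation of Lemma 2.1 (ii), define on $\mathcal U_S$

$$G_S(u)=\big(\alpha_i-\bar\alpha(a_i),\,a_i''\big)_{i\in S},\qquad\varrho_S(u)=\|v\|^2+\sum_{i\in S}\big[(\alpha_i-\bar\alpha(a_i))^2+|a_i|^2+\lambda_i^{-2}\big].$$

For $\delta$ small, the set $\{\varrho_S\le\delta\}$ stays at positive distance from the complement of $\mathcal U_S$. Hence

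$$\Sigma_S=\{u\in\mathcal U_S\cap H_+:\ G_S(u)=0,\ \varrho_S(u)\le\delta\}$$

is closed in $H_+$.

**Lemma 4.2.** *For $\delta$ small there is $c_*>0$ such that $I\ge E_S+c_*\varrho_S$ on $\Sigma_S$.*

*Proof.* Write $u=w+v$ with $w=\sum_{i\in S}\bar\alpha(a_i)\varphi_i$, and let $\mu^2=\sum\lambda_i^{-2}$. All errors $o(\cdot)$ refer to $\delta\to0$.

The centers stay apart, so for $i\neq j$

$$|\langle\varphi_i,\varphi_j\rangle|+\int\varphi_i^{2^*-1}\varphi_j=O(\mu^{n-2}).$$

This is $o(\mu^2)$ because $n\ge5$. By Lemma 2.1 (i),

$$I(w)=\sum_{i\in S}\Big[E(a_i)-\frac{\bar c_2}{2^*}\bar\alpha(a_i)^{2^*}\frac{\Delta K(a_i)}{\lambda_i^2}\Big]+o(\mu^2).$$

Since $a_i''=0$ and $\Delta K(x_i)<0$, we get $I(w)\ge E_S+\sum|a_i|^2+c\mu^2$.

The same estimates give

$$\|L_{g_0}w-Kw^{2^*-1}\|_{L^{2n/(n+2)}}\le o(\mu)+C\sum_{i\in S}\Big(\frac{|\nabla K(a_i)|}{\lambda_i}+\frac1{\lambda_i^2}\Big)+C\mu^{\frac{(n-2)(n+2)}{2n}}=o(\mu).$$

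Taylor's formula and Lemma 2.1 (ii) then yield $I(w+v)\ge I(w)-o(\mu)\|v\|+c\|v\|^2$, and the claim follows. ∎

For $e\in\mathcal E$ and $s>0$ small, put $\mathcal H_e=H_*(A^{e+s}/A^{e-s})$. From now on $s$ is so small that distinct elements of $\mathcal E\cap[0,T+1]$ are more than $4s$ apart. We set $\sigma=s/T$.

**Proposition 4.1.** *For every sufficiently small $s$ there are chains $\xi_i$ of degree $1+m_i$, with*

$$\xi_i\in A^{(1+\sigma)E_i},\qquad\partial\xi_i\in A^{E_i-2s},\tag{4.2}$$

*such that for each $e\in\mathcal E\cap[0,T-1]$:*

*(a) the products $\xi_S=\prod_{i\in S}\xi_i$ with $E_S=e$ form a basis of $\mathcal H_e$;*

*(b) if $e=2E_i$, then $\xi_i^2$ vanishes in $\mathcal H_e$.*

By (2.4) and (4.2), any product of the $\xi_i$ of total energy $e\le T$ lies in $A^{e+s}$ and has boundary in $A^{e-s}$. So the classes in the statement are well defined.

*Proof.* Fix $\delta$ and $c_*$ as in Lemma 4.2, valid for all $S$. Take cut-off functions $\chi_i$ equal to $1$ near $x_i$ and supported in disjoint balls $B_i$. On the cube $Q_i=[-\rho,\rho]^{1+m_i}$ define

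$$\zeta_i(t,a'')=(\bar\alpha(a)+t)\,\chi_i\,\varphi_{a,\lambda},\qquad a=(0,a'').$$

Here $\rho$ is fixed and small compared with $\sqrt{\delta/N}$. As $\lambda\to\infty$, uniformly on $Q_i$,

$$I(\zeta_i(t,a''))\longrightarrow(E_i-|a''|^2)\,f\Big(1+\frac t{\bar\alpha(a)}\Big),\qquad f(\theta)=\frac n2\theta^2-\frac{n-2}2\theta^{2^*}.$$

The limit is at most $E_i$, with equality only at the center of $Q_i$. Take $s<c_*\delta$ so small that the limit is below $E_i-2s$ on $\partial Q_i$. Then take $\lambda$ large. The image $\xi_i$ under $\zeta_i$ of a fundamental chain of $Q_i$ satisfies (4.2).

The case $e=0$ is contained in Lemma 4.1, so let $e>0$. For each $S$ with $E_S=e$ we construct a linear form on $\mathcal H_e$.

The set $\Sigma_S$ misses $I^{e-s}$ by Lemma 4.2. It also misses $Z$, since $\int Ku^{2^*}$ is close to $ne$ on it. Moreover $\Sigma_S\cap I^{e+s}$ is closed in $I^{e+s}$ and, again by Lemma 4.2, contained in the open set $O=\{\varrho_S<\delta\}\cap I^{e+s}$. With $D=\sum_{i\in S}(1+m_i)$, excision gives

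$$\Theta_S:\mathcal H_e\to H_*(I^{e+s},I^{e+s}\setminus\Sigma_S)\cong H_*(O,O\setminus\Sigma_S)\xrightarrow{\ G_S\ }H_*(\mathbb R^D,\mathbb R^D\setminus\{0\})=\mathbb Q.$$

The $\zeta_i$ have disjoint supports, so $\xi_S$ is the image of a fundamental chain of $\prod_{i\in S}Q_i$ under $\sum_{i\in S}\zeta_i$. As $\lambda\to\infty$ the cut-offs change this map by $o(1)$ in $W^{1,2}$. By Lemma 2.1 (ii), for $\lambda$ large it takes values in $O$, and its composition with $G_S$ tends uniformly to the identity of the cube. Hence $\Theta_S(\xi_S)=\pm1$.

If $E_{S'}=e$ and $S'\ne S$, there is $j\in S\setminus S'$. All functions in the support of $\xi_{S'}$ vanish on $B_j$, while no element of $\Sigma_S$ does. So $\Theta_S(\xi_{S'})=0$.

The classes $\xi_S$ are thus linearly independent, and Lemma 4.1 shows that they are a basis. This proves (a).

If $E_S=2E_i$, then $S$ contains some $j\ne i$, and the same argument gives $\Theta_S(\xi_i^2)=0$. By (a), the forms $\Theta_S$ separate the elements of $\mathcal H_e$, so (b) follows. ∎

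## 5 A free model for the sublevels

Let $V$ be the graded $\mathbb Q$-vector space with the following basis. Each basis vector has a degree and a *level* $\ell$.

- For every $i$, a vector $y_i$ of degree $1+m_i$ and level $E_i$.
- For every $i$ such that $y_i$ has even degree, a vector $z_i$ of odd degree $2\deg y_i+1$ and level $2E_i$.

Let $\mathcal M$ be the free graded commutative algebra on $V$. The level of a monomial is the sum of the levels of its factors. We write $\mathcal M_c$ and $\mathcal M_{<c}$ for the spans of the monomials of level $\le c$ and $<c$.

**Theorem 2.** *Assume (4.1), and let $s$ be as in Proposition 4.1. There is a differential $d$ on $\mathcal M$, which is a derivation of degree $-1$ with*

$$dy_i\in\mathcal M_{<E_i},\qquad dz_i-y_i^2\in\mathcal M_{<2E_i},$$

*and there is a morphism of differential algebras $\phi:\mathcal M\to A$, such that $\phi:\mathcal M_e\to A^{e+s}$ is an isomorphism in homology for every $e\in\mathcal E\cap[0,T-1]$.*

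*Proof.* We define $d$ and $\phi$ on the generators by induction on their level $e\in\mathcal E$, keeping

$$\phi(v)\in A^{(1+\sigma)\ell(v)},\qquad\phi(y_i)-\xi_i\in A^{E_i-2s}.\tag{5.1}$$

By (2.4) this ensures $\phi(\mathcal M_e)\subseteq A^{e+s}$. All generators have level at most $2\kappa<T-1$. For $e=0$ the assertion is in Lemma 4.1.

Let $e>0$, and suppose the construction has been carried out up to the preceding element of $\mathcal E$. By Lemma 4.1, the maps

$$\phi:\mathcal M_{<e}\to A^{e-2s}\quad\text{and}\quad\phi:\mathcal M_{<e}\to A^{e-s}\tag{5.2}$$

are isomorphisms in homology.

*Generators $y_i$ with $E_i=e$.* The chain $\partial\xi_i$ is a cycle of $A^{e-2s}$. So $\partial\xi_i=\phi(w)+\partial\beta$ for a cycle $w\in\mathcal M_{<e}$ and some $\beta\in A^{e-2s}$. Set $dy_i=w$ and $\phi(y_i)=\xi_i-\beta$.

*Generators $z_i$ with $2E_i=e$.* By (5.1), $\phi(y_i^2)$ lies in $A^{(1+\sigma)e}$ and agrees with $\xi_i^2$ modulo $A^{e-s}$. By Proposition 4.1 (b) and Lemma 4.1,

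$$\phi(y_i^2)=\partial\gamma+\theta,\qquad\gamma\in A^{(1+\sigma)e},\quad\theta\in A^{e-s}.$$

The cycle $d(y_i^2)\in\mathcal M_{<e}$ is mapped by $\phi$ to $\partial\theta$. The mapping cone of the second map in (5.2) is acyclic. Hence there are $w\in\mathcal M_{<e}$ and $\beta\in A^{e-s}$ with

$$dw=d(y_i^2),\qquad\theta=\phi(w)+\partial\beta.$$

Set $dz_i=y_i^2-w$ and $\phi(z_i)=\gamma+\beta$.

In both cases $d^2=0$, $\phi d=\partial\phi$ and (5.1) hold on the new generators.

The quotient $\mathcal M_e/\mathcal M_{<e}$ is the part of level $e$ of the complex with $dy_i=0$ and $dz_i=y_i^2$. This complex is a tensor product over $i$, and the $i$-th factor has homology spanned by $1$ and $y_i$. So the homology of the quotient has the basis $\prod_{i\in S}y_i$, $E_S=e$.

By (5.1), $\phi$ sends these elements to the classes $\xi_S$, which are a basis of $\mathcal H_e$. The five lemma and (5.2) complete the induction. ∎

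## 6 Counting critical points

We first show that if a free algebra has few persistent classes, then almost all of its generators occur in pairs of nearly equal level.

**Proposition 6.1.** *For every $\kappa\ge1$ there is $\eta=\eta(\kappa)>0$, and for every $b$ there is $b'=b'(\kappa,b)$, with the following property. Let $\mathcal M$ be the free graded commutative algebra on a finite-dimensional space $V$, with a homogeneous basis whose levels lie in $[1,2\kappa]$. Let $d$ be a derivation of degree $-1$ with $d^2=0$ and $d\mathcal M_c\subseteq\mathcal M_c$. Suppose that*

$$\operatorname{rank}\big(H_*(\mathcal M_c)\to H_*(\mathcal M_{c+\eta})\big)\le b\qquad\text{whenever }c+\eta\le2\kappa+1.\tag{6.1}$$

*Then all but $b'$ of the basis vectors of $V$ can be grouped into disjoint pairs of opposite parity whose levels differ by at most $\frac14$.*

The proof uses two elementary facts. The first concerns an exact sequence $P_c\to Q_c\to R_c$ of vector spaces, compatible with maps that increase the real parameter $c$. Then

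$$\operatorname{rank}(Q_c\to Q_{c+a+a'})\le\operatorname{rank}(R_c\to R_{c+a})+\operatorname{rank}(P_{c+a}\to P_{c+a+a'}).\tag{6.2}$$

Indeed, the elements of $Q_c$ that vanish in $R_{c+a}$ form a subspace whose codimension is at most the first rank on the right. Their images in $Q_{c+a}$ come from $P_{c+a}$.

The second fact is a variant of Barannikov's normal form, proved in the appendix. We say that an operator *lowers levels by $a$* if it maps $V_c$ into $V_{c-a}$ for all $c$, where $V_c$ is the span of the basis vectors of level $\le c$.

**Lemma 6.1.** *Let $d_1:V\to V$ have degree $-1$ and preserve each $V_c$, and suppose that $d_1^2$ lowers levels by $1$. Then there is a new basis, with the same degrees and levels and defining the same spaces $V_c$, which consists of single vectors and of pairs $(y,x)$ of length $\ell(y)-\ell(x)\in[0,\frac12)$, and which has the following property. If $d'$ sends $y$ to $x$ in each pair and kills all other basis vectors, then $d_1-d'$ lowers levels by $\frac12$.*

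*Proof of Proposition 6.1.* Let $\mathcal M^k$ be the span of the words of length $k$, and $\mathcal M^{\ge k}=\bigoplus_{j\geq k}\mathcal M^j$. Write $d=d_0+d_1+\cdots$, where $d_k$ is the derivation with $d_kV\subseteq\mathcal M^k$. All levels in $V$ are at least $1$, so $d_0$ lowers levels by $1$. The same is then true of $d_1^2=-d_0d_2$ on $V$.

Fix a basis as in Lemma 6.1. Let $\nu(a,c)$ be the number of its vectors of level $\le c$ that do not belong to a pair of length $\le a$. We must bound $\nu(\frac14,2\kappa)$.

For a filtered complex $W$ we work with the quotients $W_c/W_{c-1/2}$. On them $d_0$ vanishes and $d_1$ coincides with $d'$. So the spaces $\mathcal M^{\ge k}$ give subcomplexes, $\mathcal M^{\ge1}$ gives a direct summand, and the successive quotients are the $\mathcal M^k$ with the derivation induced by $d'$. Put

$$\operatorname{rk}(W,a,c)=\max_{c'\le c}\ \operatorname{rank}\big(H_*(W_{c'}/W_{c'-1/2})\to H_*(W_{c'+a}/W_{c'+a-1/2})\big).$$

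Let $m=\lceil2\kappa+1\rceil$, so that all words of level $\le2\kappa+1$ have length $\le m$. Set

$$\eta=\tfrac18(2m)^{-2m},\qquad\text{and let }\ 2\eta\le a\le\tfrac1{8m},\quad c\le2\kappa.$$

*Step 1: the whole algebra.* Apply (6.2) to the exact sequence
$$H_*(\mathcal M_{c'})\to H_*(\mathcal M_{c'}/\mathcal M_{c'-1/2})\to H_{*-1}(\mathcal M_{c'-1/2}).$$
With (6.1) this gives

$$\operatorname{rk}(\mathcal M^{\ge1},a,2\kappa+\tfrac14)\le2b.\tag{6.3}$$

*Step 2: words of length $k\ge2$.* In characteristic zero $\mathcal M^k$ is a filtered direct summand of $(V^{\otimes k},d')$. The latter is a direct sum of tensor products of pairs and single vectors.

Suppose one factor of such a product is a pair $(y,x)$ of length $\le a$. Then $x\mapsto y$ induces a contraction of the product that raises levels by at most $a$. Such a summand contributes nothing to $\operatorname{rk}(\cdot,a,\cdot)$.

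In the other summands, a basis tensor of level $\le c+\frac14$ has all its factors of level $\le c-\frac34$. Therefore

$$\operatorname{rk}(\mathcal M^k,a,c+\tfrac14)\le\nu(a,c-\tfrac12)^k.\tag{6.4}$$

*Step 3: the generators.* Apply (6.2) to the exact homology sequences of $\mathcal M^{\ge k+1}\subseteq\mathcal M^{\ge k}$. For $k=2,\dots,m$ this bounds the ranks for $\mathcal M^{\ge2}$, at the cost of a total shift $(m-1)a$. For $k=1$ we use the part $H_*(\mathcal M^{\ge1})\to H_*(V)\to H_{*-1}(\mathcal M^{\ge2})$. Since $ma\le\frac18$, (6.3) and (6.4) give

$$\operatorname{rk}(V,ma,c+\tfrac18)\le2b+\sum_{k=2}^m\nu(a,c-\tfrac12)^k.$$

Conversely, let $x$ have level $\le c$ and be either a single vector or the lower end of a pair of length $>2ma$. Let $c'$ be the point of $ma\,\mathbb Z$ in $[\ell(x),\ell(x)+ma)$. Then $x$ defines a class in $H_*(V_{c'}/V_{c'-1/2})$ that survives the shift by $ma$. For fixed $c'$ the images of these classes are linearly independent.

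At most $1/a$ points $c'$ occur, and there are no more upper ends than lower ends below level $c$. Hence

$$\nu(2ma,c)\le\frac2a\Big(2b+\sum_{k=2}^m\nu(a,c-\tfrac12)^k\Big).\tag{6.5}$$

*Step 4: iteration.* For $0\le j\le2m$ let

$$a_j=\tfrac14(2m)^{j-2m},\qquad c_j=2\kappa-m+\tfrac j2.$$

Then $\nu(a_0,c_0)=0$ because $c_0<1$. By (6.5), $\nu(a_{j+1},c_{j+1})$ is bounded in terms of $\kappa$, $b$ and $\nu(a_j,c_j)$. After $2m$ steps we obtain a bound $b'$ for $\nu(\frac14,2\kappa)$. ∎

*Proof of Theorem 1.* Let $\eta=\eta(\kappa)$ be as in Proposition 6.1. Take $\epsilon$ and $b$ from Corollary 3.1, applied with $\eta/2$ in place of $\eta$. Let $K$ be a positive Morse function satisfying (1.2), (1.5) and (2.2), and suppose that (4.1) holds. We bound $N=\sharp\,\mathcal C_-(K)$.

Apply Theorem 2 with $s<\eta/2$. To check (6.1), let $c\ge0$ with $c+\eta\le T-1$. Let $e\le c$ and $e'\le c+\eta$ be the largest such elements of $\mathcal E$, and put $c'=\max(e'+s,c+\eta)$. By Theorem 2 and Lemma 4.1, the map in (6.1) is identified with

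$$H_*(A^{e+s})\to H_*(A^{c'}).$$

Since $c'-(e+s)\ge\eta/2$, its rank is at most $b$. So Proposition 6.1 applies.

Let $P(c)$ be the number of $y_i$ of even degree with $E_i\ge c$. There are then $P(c)$ generators $z_i$ of level $\ge2c$, and they are odd. All but $b'$ of them are paired with distinct even generators of level at least $2c-\frac14$, which for $c\ge1$ is at least $\frac32c$. The only even generators are among the $y_i$. Hence

$$P(c)\le P(\tfrac32c)+b'\qquad\text{for }c\ge1.$$

Since $P(c)=0$ for $c>\kappa$, the number of even $y_i$ satisfies

$$P(1)\le b'(1+\log_{3/2}\kappa).$$

The pairing also shows that there are at most $P(1)+b'$ odd $y_i$. Altogether

$$N\le b'(3+2\log_{3/2}\kappa).$$

Choose $N_0$ larger than the right-hand side. If $N\ge N_0$, then (4.1) fails, so (1.1) has a solution with $I(u)\le T\le4\kappa\min E$. Its total scalar curvature is $\int Ku^{2^*}=nI(u)$, which gives the stated bound. ∎

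Corollary 1.1 follows, because for large $j$ the functions $K_j$ satisfy (1.5) with the same $\Lambda$ and $r$.

## 7 Appendix

### 7.1 The subcritical estimate

*Proof of Lemma 3.1.* Let $q=2^*-\tau$, $u(x_0)=\max u$, $\mu=u(x_0)^{-\frac{q-2}2}$ and $r=d(x_0,\cdot)$. We may assume that $\mu$ is small. It suffices to prove $\tau\le C\mu^c$ for some $c>0$.

After rescaling by $\mu$, the function $u/u(x_0)$ is bounded by $1$ and has bounded Laplacian. So it exceeds $\frac12$ on a ball of fixed radius, and

$$\int_{B_\mu(x_0)}u^q\ge c\,u(x_0)^q\mu^n=c\,u(x_0)^{\frac{n-2}2\tau}\ge c.\tag{7.1}$$

*A neck with little energy.* Divide $\{\mu<r<\mu^{1/2}\}$ into $k$ annuli of equal modulus. On one of them $\int u^{2^*}\le C/k$. Write it as $\{r_0/R<r<r_0R\}$, where $R=\mu^{-1/(4k)}$. For $k$ fixed and large, the potential $Ku^{q-2}\le C(1+u^{2^*-2})$ is then small in $L^{n/2}$ on this annulus.

For small $\theta>0$ put

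$$\psi=\big(R^\theta e^{-\theta|\log(r/r_0)|}-1\big)_+,\qquad\text{so that }\ |\nabla\psi|\le\theta\,\frac{1+\psi}r.$$

Testing the equation with $\psi^2u$ gives

$$\|\psi u\|^2=\int Ku^{q-2}(\psi u)^2+c_n\int|\nabla\psi|^2u^2.$$

By Sobolev's and Hardy's inequalities, the right-hand side is at most $\frac12\|\psi u\|^2+C\int u^2r^{-2}$, provided $k$ is large and $\theta$ is small. Hence $\|\psi u\|\le C$.

On $\Omega=\{r_0\le r\le2r_0\}$ we have $\psi\ge cR^\theta$. The same two inequalities therefore give

$$\int_\Omega\big(|\nabla u|^2+r^{-2}u^2+u^q\big)\le CR^{-2\theta}.\tag{7.2}$$

*Pohozaev's identity.* Let $\chi=\chi(r/r_0)$ be a cut-off function equal to $1$ for $r\le r_0$ and to $0$ for $r\ge2r_0$. Test the equation with $\chi\,(r\partial_ru+\frac{n-2}2u)$.

The terms containing $\nabla\chi$ are bounded by (7.2). The terms containing $\nabla K$, $R_{g_0}$ or $\nabla(r\partial_r)-\mathrm{Id}$ are $O(r_0)$, since the energy is bounded. The remaining gradient terms cancel, and we are left with

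$$\Big(\frac nq-\frac{n-2}2\Big)\int\chi Ku^q=O(R^{-2\theta}+r_0).$$

The factor on the left equals $\frac{n-2}{2q}\tau$, and $\mu\le r_0\le\mu^{1/2}$. By (7.1), $\tau\le C\mu^c$. ∎

### 7.2 The normal form

*Proof of Lemma 6.1.* We argue by induction on $\dim V$. If $d_1$ lowers levels by $\frac12$, we declare all vectors single. Otherwise choose basis vectors $y$ and $x$ such that $x$ occurs in $d_1y$ and $\ell(y)-\ell(x)<\frac12$ is minimal.

By minimality, the following changes of basis preserve degrees and the filtration. First replace $x$ by $d_1y$. Then replace each other basis vector $w\neq y$ by $w-cy$, with $c$ chosen so that $x$ no longer occurs in its image.

Now $d_1x=d_1^2y$ has level at most $\ell(y)-1\le\ell(x)-\frac12$. For the other basis vectors $w$, the coefficient of $y$ in $d_1w$ equals that of $x$ in $d_1^2w$. It therefore vanishes unless $\ell(w)\ge\ell(x)+1\ge\ell(y)+\frac12$.

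Up to an operator that lowers levels by $\frac12$, the map $d_1$ is thus the direct sum of $y\mapsto x$ and of its compression $\bar d$ to the span of the other vectors. Since $x$ does not occur in any $d_1w$, and $d_1y=x$, the square $\bar d^{\,2}$ is the compression of $d_1^2$. So it lowers levels by $1$, and the induction hypothesis applies to $\bar d$. ∎

### 7.3 List of constants

The constants are listed in the order in which they are chosen. Those in the last row do not enter $N_0$.

| Constant | Depends on | Defined in |
|---|---|---|
| $\kappa,\ T$ | $n,\Lambda$ | (2.2) |
| $m,\ \eta$ | $n,\Lambda$ | Proposition 6.1 |
| $\epsilon$ | $n,\Lambda$ | Corollary 3.1 |
| $b,\ b',\ N_0$ | $M,g_0,\Lambda,r$ | Corollary 3.1, Section 6 |
| $\delta,\ \rho,\ s,\ \sigma,\ \lambda$ | the above and $K$ | Section 4 |
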